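\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\om}{\omega}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[Uniqueness of the Contiguous Vortex-Patch Dipole]{Uniqueness of the Steady Contiguous Vortex-Patch Dipole of the 2D Incompressible Euler Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the contiguous vortex-patch dipole of the 2D incompressible Euler equation, also called the Sadovskii vortex patch, is unique up to translation and rescaling. Apart from the odd symmetry of the dipole, no symmetry, regularity, or variational property is assumed. Hence the fixed-point construction and the variational constructions all give the same strictly convex patch, and this single patch is orbitally stable. The proof shows that any such patch is a union of half-discs centered on the axis of contact, and then compares the boundary slopes of two patches after a dilation.
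\end{abstract}

\maketitle

\section{Introduction}
This paper concerns traveling vortex patches of the 2D incompressible Euler equation
\begin{equation}\label{eqt:Euler}
\om_t+u\cdot\nabla\om=0,\qquad u=-\nabla^\perp(-\Delta)^{-1}\om,\qquad \nabla^\perp=(-\partial_y,\partial_x).
\end{equation}
A compactly supported profile $\om(x,y)$ moves rigidly in the $x$-direction with speed $c$ exactly when
\begin{equation}\label{eqt:steady}
\nabla^\perp\psi\cdot\nabla\om=0,\qquad \psi=(-\Delta)^{-1}\om-cy.
\end{equation}
A vortex-patch dipole is a solution of the form $\om=\one_\Omega-\one_{\Omega^-}$, where $\Omega$ lies in the upper half-plane and $\Omega^-$ is its mirror image. In a contiguous dipole the two patches touch, so that $\partial\Omega$ and the $x$-axis lie on the same level set $\{\psi=0\}$.

Such a solution was found numerically by Sadovskii \cite{Sad}, and it appears in computations as the end of the branch of translating patch pairs \cite{Pie,ST}. Its existence was proved in 2024 by Huang--Tong \cite{HT25} with a fixed-point method, and independently by Choi--Jeong--Sim \cite{CJS} by maximizing the kinetic energy. On the basis of their computations, Huang and Tong conjectured that the solution is unique up to rescaling and that its support is convex.

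Much has been learned since. Abe--Choi--Jeong--Sim--Woo \cite{ACJSW} obtained the patch from a scaling-invariant variational problem and proved the stability of a set of maximizers. Huang--Tong \cite{HT26} gave a dual construction in terms of the stream function and described the boundaries of the extremal patches. Qin--Sim--Woo \cite{QSW} obtained a similar description, and used the second variation of the energy to prove that every maximizing patch is convex with positive curvature. Del Pino--Musso--Wei \cite{dPMW} proved nondegeneracy modulo translations at a Sadovskii patch, which was then used in \cite{dPJMW} to construct colliding vortex rings. These results concern either energy maximizers or the linearized problem. They leave open whether the maximizer is unique and whether the patch of \cite{HT25} is a maximizer. The question whether all Sadovskii patches have the same shape is posed as a central open problem in \cite[Section 1.5]{QSW}. We answer it.

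\begin{theorem}\label{thm:main_informal}
Let $\Omega$ be a non-empty bounded open subset of the upper half-plane, and let $\om=\one_\Omega-\one_{\Omega^-}$. Suppose that, for some $c\in\R$, the stream function $\psi$ in \eqref{eqt:steady} vanishes on $\partial\Omega$. Then, after a horizontal translation and a dilation, $\om$ is the dipole constructed in \cite{HT25}. Its support is strictly convex.
\end{theorem}

Theorem \ref{thm:main_formal} below adds quantitative information on the boundary. It follows that the patches of \cite{HT25,CJS,ACJSW,HT26} coincide, and that the stability theorem of \cite{ACJSW} holds for one traveling wave rather than for a set of them (Corollary \ref{cor:stability}). Convexity comes out of the proof of uniqueness, without use of \cite{QSW} or of the energy.

The classical uniqueness theorems of this kind are those of Amick--Fraenkel \cite{AF} for Hill's vortex and of Burton \cite{Bur} for the Lamb--Chaplygin dipole. Both lift the problem to a higher dimension, where moving planes reduce it to an ODE. For the patch, the function $F=\psi/y$ of \cite{HT25} also has a lift to $\R^4$, as exploited in \cite{HT26,QSW}. But the lifted equation contains the weight $1/y$, so its solutions are not radial, and two unknown shapes have to be compared directly. The usual comparison of nested domains is not available either, since an overall dilation is an unstable direction of this free boundary problem.

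We compare slopes instead of domains. The proof has three steps. First, every solution is symmetric, and its boundary is a monotone graph with a universal behavior at the axis. Second, every solution is a union of half-discs centered on the axis. Third, given two solutions, we dilate one of them until its boundary is at every height at least as steep as that of the other, with equality at some height. We then translate it so that the two boundaries are tangent there. The half-disc property gives a sign to the kernel that represents the tangential derivative of $F$, and all parts of the symmetric difference of the two patches then contribute with the same sign. This is a contradiction unless the patches agree.

The first step adapts known symmetry methods, which are credited where they are used. The second combines a three-point maximum principle, in the tradition of Gabriel \cite{Gab} and Korevaar \cite{Kor}, with the sliding method of Berestycki--Nirenberg \cite{BN}. As for the third, comparison with a dilated copy is an old device for free streamlines (see \cite{Ser}), and at the linearized level the dilation is combined with estimates of the Green function in the convexity proof of \cite{QSW}.

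Section \ref{sec:main} contains the setting and the full statement. The three steps occupy Sections \ref{sec:apriori}, \ref{sec:discs}, and \ref{sec:uniqueness}. Identities for the Green function are collected in Appendix \ref{apx:formulas}.

\section{Contiguous vortex-patch dipoles}\label{sec:main}
By odd symmetry we work in $\HH:=\{z=(x,y):y>0\}$. For a bounded set $\Omega\subset\HH$, put
\[
\phi(z):=\int_\Omega G(z,z')\dd z',\qquad G(z,z'):=\frac1{4\pi}\ln\frac{(x-x')^2+(y+y')^2}{(x-x')^2+(y-y')^2}.
\]
Then $-\Delta\phi=\one_\Omega$, the function $\phi$ belongs to $C^{1,\alpha}(\overline\HH)$ for all $\alpha<1$, and it vanishes on the axis and at infinity. We write $e_1=(1,0)$.

\subsection{Assumptions on $\Omega$}
We use only the boundary condition.

\begin{definition}\label{def:patch}
A \emph{Sadovskii patch} is a non-empty bounded open set $\Omega\subset\HH$ such that, for some $c\in\R$, the function $\psi:=\phi-cy$ vanishes on $\partial\Omega$.
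\end{definition}

For example, suppose that $\partial\Omega$ is a rectifiable Jordan curve meeting the axis and that $\one_\Omega-\one_{\Omega^-}$ solves \eqref{eqt:steady} weakly. Then $\psi$ is constant along $\partial\Omega$, so $\Omega$ is a Sadovskii patch. The definition also covers every nonzero, compactly supported solution of $\om=\one_{\{\psi>0\}}$ in $\HH$, which is the equation satisfied by the variational patches.

If $\Omega$ is a Sadovskii patch, then so is $\lambda\Omega+be_1$ for $\lambda>0$ and $b\in\R$. By \cite[Theorem 2.2]{HT25}, there is a Sadovskii patch
\[
\Omega_*=\{(x,y):|x|<1,\ 0<y<f_*(x)\},
\]
where $f_*\in C[-1,1]$ is even, positive on $(-1,1)$, and zero at $\pm1$.

\subsection{Reformulation of the problem}
Let $\Omega$ be a Sadovskii patch. Since $\phi>0$ in $\HH$, we have $c>0$. The maximum principle gives $\psi>0$ in $\Omega$ and $\psi\le0$ in $\HH\setminus\overline\Omega$. As in \cite{HT25}, set
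\[
F(x,y):=\frac{\phi(x,y)}{y}-c,\qquad F(x,0):=\phi_y(x,0)-c.
\]
Then $F\in C(\overline\HH)\cap C^{1,\alpha}_{loc}(\HH)$, $F>-c$, $F\to-c$ at infinity, and
\[
\Omega=\{z\in\HH:F(z)>0\}.
\]
We also regard functions of $(x,y)$ as functions of $X=(x,\eta)\in\R\times\R^3$, with $y=|\eta|$. By \eqref{eqt:G_lift},
\begin{equation}\label{eqt:Newton}
F(X)+c=\frac1{4\pi^2}\int_{\R^4}\frac{\varrho(X')}{|X-X'|^2}\dd X',\qquad \varrho:=\frac{\one_{\{F>0\}}}{|\eta|}.
\end{equation}
In particular,
\begin{equation}\label{eqt:F_PDE}
\Delta_4F:=F_{xx}+F_{yy}+\frac2yF_y=-\frac1y\one_\Omega,
\end{equation}
and $F$ is harmonic in the open subset $\{F<0\}$ of $\R^4$, including its points on the axis.

\subsection{Main result}
The full version of Theorem \ref{thm:main_informal} reads as follows.

\begin{theorem}\label{thm:main_formal}
Every Sadovskii patch equals $\lambda\Omega_*+be_1$ for some $\lambda>0$ and $b\in\R$. Moreover, $f=f_*$ satisfies
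\begin{equation}\label{eqt:pinching}
0<-f''(x)\le\frac{1+f'(x)^2}{f(x)},\qquad x\in(-1,1),
\end{equation}
and
\begin{equation}\label{eqt:f_corner}
-f'(x)=\Big(\frac4\pi+o(1)\Big)\ln\frac1{1-x}\qquad\text{as }x\to1^-.
\end{equation}
\end{theorem}

The upper bound in \eqref{eqt:pinching} says that $x^2+f(x)^2$ is convex, which is the half-disc property. The logarithmic behavior at the endpoints goes back to the formal analysis in \cite{ST}, and it was proved up to constant factors in \cite{HT25,HT26,QSW} for the patches considered there.

\begin{corollary}\label{cor:stability}
Let $\lambda$ be such that $\int_{\lambda\Omega_*}y\dd z=1$. The maximizers of the kinetic energy $\frac12\iint G(z,z')\om(z)\om(z')\dd z\dd z'$ under the constraints $0\le\om\le1$ and $\int_\HH y\om\dd z\le1$ are exactly the horizontal translates of $\one_{\lambda\Omega_*}$.

Furthermore, for every $\varepsilon>0$ there is $\delta>0$ with the following property. If $A_0\subset\HH$ is bounded and measurable and $\int_{A_0\triangle\Omega_*}(1+y)\dd z<\delta$, then the solution $\one_{A(t)}-\one_{A(t)^-}$ of \eqref{eqt:Euler} with $A(0)=A_0$ satisfies
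\[
\inf_{b\in\R}\int_{A(t)\triangle(\Omega_*+be_1)}(1+y)\dd z<\varepsilon\qquad\text{for all }t\in\R.
\]
\end{corollary}

\begin{proof}
By \cite[Theorem 6.1]{ACJSW} (see also \cite[Theorem 1.1]{QSW}), maximizers exist, and each one has impulse $1$, has compact support, and solves $\om=\one_{\{\psi>0\}}$ for some $c>0$. Theorem \ref{thm:main_formal} gives the first claim. By \cite[Theorem 1.3(i)]{ACJSW}, the set of maximizers of least area is Lyapunov stable among bounded patches for the distance $\int_{A\triangle A'}(1+y)\dd z$. This set is now a single orbit of translations, and the second claim follows by rescaling.
\end{proof}

\section{A priori properties of a patch}\label{sec:apriori}
In this section and the next, $\Omega$ is an arbitrary Sadovskii patch. We first show that it has the shape that is postulated in \cite{HT25} and derived for extremal patches in \cite{HT26,QSW}. We then prove three estimates for $\nabla F$.

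\subsection{Symmetry and monotonicity}
The first proof is an infinitesimal form of the continuous Steiner symmetrization used in \cite{CHVY,GPSY}.

\begin{lemma}\label{lem:symmetry}
After a horizontal translation, $F$ is even in $x$, $F_x<0$ for $x,y>0$, and $F(\cdot,0)$ is strictly decreasing on $[0,\infty)$.
\end{lemma}

\begin{proof}
Each horizontal section of $\Omega$ is a disjoint union of open intervals. For $z\in\Omega$, let $M(z)$ be the midpoint of the interval containing $z$. The endpoints are semicontinuous in $z$, so $M$ is bounded and measurable. As $\phi$ takes the same value at the two ends of each interval, $\int_\Omega M\phi_x\dd z=0$. The kernel $G_x$ is integrable on $\Omega\times\Omega$ and changes sign when $z$ and $z'$ are exchanged. Hence
\begin{equation}\label{eqt:midpoint}
\int_\Omega\int_\Omega\big(M(z)-M(z')\big)G_x(z,z')\dd z\dd z'=0.
\end{equation}
For fixed $y\ne y'$ we have $G=\gamma(x-x')$, where $\gamma$ is smooth and even and $\gamma'<0$ on $(0,\infty)$. Let $I,I'$ be bounded intervals, and let $d$ be the midpoint of $I$ minus that of $I'$. Then
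\[
\int_I\int_{I'}\gamma'(x-x')\dd x'\dd x=\int_0^\infty\gamma'(s)\big(n(s)-n(-s)\big)\dd s,\qquad n(s):=|I\cap(I'+s)|.
\]
Here $n$ is a nonzero, compactly supported, non-increasing function of $|s-d|$. So the integral is negative if $d>0$ and positive if $d<0$. Thus \eqref{eqt:midpoint} forces $M$ to be constant almost everywhere, and we translate so that this constant is $0$.

Up to a null set, we now have $\Omega=\{|x|<g(y)\}$ for some $g\ge0$. Therefore $F$ is even in $x$, and
\begin{equation}\label{eqt:Fx}
-F_x(z)=\frac1y\int_0^\infty\Big(G\big(z,(g(y'),y')\big)-G\big(z,(-g(y'),y')\big)\Big)\dd y'.
\end{equation}
For $x>0$ the integrand is positive wherever $g(y')>0$. Finally,
\[
F(x,0)+c=\frac1\pi\int_0^\infty\int_{-g(y')}^{g(y')}\frac{y'}{(x-x')^2+y'^2}\dd x'\dd y',
\]
and the inner integral is strictly decreasing in $x\ge0$ wherever $g(y')>0$.
\end{proof}

For the vertical direction we use moving planes \cite{GNN} in integral form \cite{CLO}.

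\begin{lemma}\label{lem:vertical}
$F_y<0$ in $\HH$.
\end{lemma}

\begin{proof}
For $p>0$, let $\Sigma_p=\{\eta_1>p\}\subset\R^4$, and let $X^p$ be the reflection of $X$ in $\partial\Sigma_p$. Let $J$ be the set of $p>0$ such that $F(X^p)\ge F(X)$ for all $X\in\Sigma_p\cap\{F>0\}$. It is closed in $(0,\infty)$, and it contains all large $p$ because $\{F>0\}$ is bounded.

Let $p\in J$. The reflection strictly decreases $|\eta|$ on $\Sigma_p$. Hence $\varrho_p(X):=\varrho(X^p)-\varrho(X)$ is nonnegative on $\Sigma_p$ and positive on a set of positive measure. By \eqref{eqt:Newton},
\begin{align*}
F(X^p)-F(X)&=\frac1{4\pi^2}\int_{\Sigma_p}\Big(\frac1{|X-X'|^2}-\frac1{|X^p-X'|^2}\Big)\varrho_p(X')\dd X'>0,&&X\in\Sigma_p,\\
\partial_{\eta_1}F(X)&=-\frac1{2\pi^2}\int_{\Sigma_p}\frac{\eta_1'-p}{|X-X'|^4}\,\varrho_p(X')\dd X'<0,&&X\in\partial\Sigma_p.
\end{align*}
Suppose that $p_n\to p$ with $p_n\notin J$. There are points $X_n\in\Sigma_{p_n}\cap\{F>0\}$ with $F(X_n^{p_n})<F(X_n)$, and a subsequence converges. A limit in $\Sigma_p$ contradicts the first inequality. A limit on $\partial\Sigma_p$ contradicts the second, since $F$ is $C^1$ away from the axis. So $J$ is open, $J=(0,\infty)$, and the second inequality proves the lemma.
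\end{proof}

Thus $F$ is strictly decreasing in both $|x|$ and $y$ on $\overline\HH$, and $F(0,0)>0$. After a dilation we may assume that $F(\pm1,0)=0$. We then call $\Omega$ \emph{normalized}, and we assume this from now on. By the implicit function theorem,
\[
\Omega=\{|x|<1,\ 0<y<f(x)\}=\{0<y<h,\ |x|<g(y)\},
\]
where $f\in C[-1,1]\cap C^1(-1,1)$ is even, $f(1)=0$, $h=f(0)$, and $g$ is the inverse of $f|_{[0,1]}$. We extend $f$ by zero to $\R$ and write
\[
\Gamma:=\partial\Omega\cap\HH,\qquad \sigma(y):=-g'(y)=\frac{F_y}{F_x}(g(y),y),\qquad\sigma(h):=\infty.
\]
The function $\sigma:(0,h]\to(0,\infty]$ is continuous, and $\int_0^h\sigma\dd y=1$.

We also need the known regularity of $\Gamma$ away from the axis: $f$ is analytic on $(-1,1)$, and $F|_\Omega$ is $C^2$ up to $\Gamma$. This is shown in the proof of \cite[Theorem 5.2]{HT25}, using \cite{KNS}. That argument is local, and it only requires that $\Gamma$ be a graph on which $F=0$ and $F_y\ne0$.

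\subsection{Derivative estimates of $F$}
Let $H>0$ be the kernel defined in \eqref{eqt:GH}. Put
\[
P(x):=(x,f(x)),\qquad a(x):=x+f(x)f'(x),
\]
so that the normal to $\Gamma$ at $P(x)$ meets the axis at $(a(x),0)$. The kernel $H(z,\cdot)$ has a logarithmic singularity at $z$ and vanishes on the axis. Integrating \eqref{eqt:id1} and \eqref{eqt:id2} over $\Omega$, we obtain for $z\in\HH$
\begin{align}
-yF_y(z)&=\int_{-1}^1H(z,P(x'))\dd x'+\int_\Omega\frac{H(z,z')}{y'}\dd z',\label{eqt:Fy}\\
y(yF_x-xF_y)(z)&=\int_{-1}^1H(z,P(x'))\,a(x')\dd x'+\int_\Omega\frac{H(z,z')}{y'}\,x'\dd z'.\label{eqt:Frot}
\end{align}
Formula \eqref{eqt:Fy} and the boundedness of $F_y$ are due to \cite{HT25}. We need an explicit bound, because the threshold $3/4$ enters in Lemma \ref{lem:interior}.

\begin{lemma}\label{lem:Fy_bound}
We have $-F_y\le m_0:=\frac12+\frac\pi{16}<\frac34$ on $\Omega\cup\Gamma$.
\end{lemma}

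\begin{proof}
Let $z\in\Gamma$ with $x\ge0$, and split both integrals in \eqref{eqt:Fy} at $x'=x$. For $x'>x$ we have $f(x')\le y$, and $H$ is increasing in $y'\in(0,y)$. By \eqref{eqt:H_line}, this part is at most
\[
\int_x^\infty H\big(z,(x',y)\big)\dd x'+\int_0^y\!\int_x^\infty\frac H{y'}\dd x'\dd y'=\frac y6+\frac y{12}.
\]
By \eqref{eqt:H_sup} and \eqref{eqt:H_line}, the part $x'<x$ is at most $\pi y/16+y/4$. This proves the bound on $\Gamma$.

The function $v=-yF_y-m_0y=F-\psi_y-m_0y$ is continuous on $\overline\Omega$, zero on the axis, and nonpositive on $\Gamma$. Differentiating \eqref{eqt:F_PDE} gives
\[
-\Delta v+\frac2{y^2}v=\frac{1-2m_0}y<0\qquad\text{in }\Omega.
\]
So $v$ has no positive maximum, and $v\le0$.
\end{proof}

\begin{lemma}\label{lem:corner}
We have $\sigma(y)\ln(1/y)\to\pi/4$ as $y\to0^+$.
\end{lemma}

\begin{proof}
Let $z=(x,y)=(g(y),y)$ with $y\to0$. For each $y'\in(0,h)$, the integrand in \eqref{eqt:Fx} divided by $y$ has a positive limit. Fatou's lemma gives $\liminf(-F_x(z))>0$. By Lemma \ref{lem:Fy_bound}, $\sigma$ is bounded near $0$.

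The second term in \eqref{eqt:Fx} contributes $O(1)$, since $G\le yy'/(\pi|z-z'|^2)$. Suppose that $\sigma\le L$ on $(0,\delta)$. The bound $G\ge1/(2\pi\zeta)$, with $\zeta$ as in \eqref{eqt:GH}, gives
\[
-F_x(z)\ge\frac1\pi\int_y^\delta\frac{y'\dd y'}{(1+L^2)y'^2+y^2}-O(1)=\frac{\ln(1/y)}{\pi(1+L^2)}-O(1).
\]
Hence $\sigma(y)\to0$, and $L$ can be taken arbitrarily small. In the other direction,
\[
-F_x(z)\le\frac1{2\pi y}\int_0^h\ln\frac{y+y'}{|y-y'|}\dd y'=\frac1\pi\ln\frac1y+O(1).
\]
Thus $-F_x(z)/\ln(1/y)\to1/\pi$.

It remains to show that $-F_y(z)\to1/4$. Divide \eqref{eqt:Fy} by $y$ and substitute $z'=(x+ys,yt)$. Since $\sigma\to0$, we have $(g(yt)-x)/y\to0$ for each $t>0$. So the indicator of the rescaled patch tends almost everywhere to that of $\{s<0\}$, and the area term tends to $1/4$ by \eqref{eqt:H_line}. Also, $f(x+ys)/y$ tends to $\infty$ for $s<0$ and to $0$ for $s>0$. In both cases the integrand of the boundary term tends to $0$, and \eqref{eqt:H_sup} provides an integrable majorant.
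\end{proof}

\begin{lemma}\label{lem:angular}
We have $yF_x-xF_y\ge0$ for $x\ge0$, $y>0$.
\end{lemma}

\begin{proof}
The function $a$ is odd. On $(0,1)$ we have $ff'=-f/\sigma(f)$, so by Lemma \ref{lem:corner} $a$ extends continuously to $[0,1]$, with $a(0)=0$ and $a(1)=1$. On $\Gamma$ we have $yF_x-xF_y=-aF_y$.

Suppose that $a_*:=\min_{[0,1]}a<0$, attained at $x\in(0,1)$. At $z=P(x)$, \eqref{eqt:Fy} and \eqref{eqt:Frot} give
\[
0=\int_{-1}^1H(z,P(x'))\big(a(x')-a_*\big)\dd x'+\int_\Omega\frac{H(z,z')}{y'}(x'-a_*)\dd z'.
\]
Pair each point with $x'>0$ with its mirror image, where the kernel has a value $\bar H\in(0,H]$. For $q=a(x')$ or $q=x'$,
\[
H(q-a_*)+\bar H(-q-a_*)=(H-\bar H)(q-a_*)-2a_*\bar H>0.
\]
This is a contradiction, so $a\ge0$ on $[0,1]$. The same pairing in \eqref{eqt:Frot} now proves the lemma.
\end{proof}

\section{Inscribed half-discs}\label{sec:discs}
This section proves the geometric fact on which the comparison of two patches rests.

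\begin{proposition}\label{prop:discs}
The function $x^2+f(x)^2$ is convex on $\R$. Consequently, for each $x\in(-1,1)$, the patch $\Omega$ contains the open upper half-disc with center $(a(x),0)$ whose boundary passes through $P(x)$.
\end{proposition}

\subsection{Triples}
Let $w=x^2+y^2$. The map $\Pi(z):=(x,w)$ is a homeomorphism of $\overline\HH$ onto the strictly convex set $\{w\ge x^2\}$. Straight lines correspond to half-circles centered on the axis and to vertical rays. We call these curves \emph{geodesics}. The set $\Pi(\{F\le0\})$ is the epigraph of $x^2+f(x)^2$, and we must show that it is convex.

Write $F=U\circ\Pi$. By Lemmas \ref{lem:vertical} and \ref{lem:angular},
\begin{equation}\label{eqt:U_monotone}
U\text{ is strictly decreasing in }w,\qquad U(0,w)\le U(x,w).
\end{equation}
For $x=0$ and $y>h$ we have $F_{xx}\le0$, so \eqref{eqt:F_PDE} gives $4y^2U_{ww}=-F_{xx}-3F_y/y>0$. As $s\mapsto-1/s$ is convex and increasing for $s<0$,
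\begin{equation}\label{eqt:U_convex}
w\mapsto-1/U(0,w)\quad\text{is convex on }(h^2,\infty).
\end{equation}

A \emph{triple} consists of points $z_0,z_1,z_2\in\overline\HH$ and weights $\theta_1,\theta_2\ge0$ such that
\[
\theta_1+\theta_2=1,\qquad\Pi(z_0)=\theta_1\Pi(z_1)+\theta_2\Pi(z_2),\qquad x_0\ge0.
\]
Sums over $i$ will run over $i=1,2$. For $t\ge0$ let $F^t(z):=F(z+te_1)$, and note that $F^t<F$ on $\{x\ge0\}$ if $t>0$. We study the inequality
\begin{equation}\label{eqt:three_point}
F^t(z_0)\le\max\{F(z_1),F(z_2)\},
\end{equation}
first outside the patch and then inside, and finally decrease $t$ to $0$.

\subsection{The exterior estimate}
Outside the patch we prove a convexity inequality for $-1/F$, which is stronger than \eqref{eqt:three_point}.

\begin{lemma}\label{lem:exterior}
Let $t\ge0$. Suppose that $F^t(z_0)\le0$ for every triple with $F(z_1),F(z_2)\le0$. Then \eqref{eqt:three_point} holds for all these triples.
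\end{lemma}

\begin{proof}
Only triples with $F(z_1),F(z_2)<0$ need to be considered. Fix $t'>t$ and $\epsilon>0$, and set
\[
V:=-\frac1F,\qquad W:=-\frac1{F^{t'}}+\epsilon,\qquad K:=\sup\frac{W(z_0)}{\sum\theta_iV(z_i)},
\]
with the supremum taken over such triples. On the closed set $\{x\ge0,\ F^t\le0\}$, the function $F^{t'}$ is negative and tends to $-c$ at infinity, so $W$ is bounded there. Since $V>1/c$, $K$ is finite. It suffices to prove that $K\le1+c\epsilon$. Indeed, letting $\epsilon\to0$ then gives $-1/F^{t'}(z_0)\le\max_iV(z_i)$, and we let $t'\to t$. Suppose therefore that $K>1+c\epsilon$.

We first show that $K$ is attained. Along a maximizing sequence, $z_0$ is bounded, because $W\to1/c+\epsilon$ at infinity. Hence $\theta_iw_i$ and $\theta_iV(z_i)$ are bounded. Suppose that, along a subsequence, one weight tends to zero, say $\theta_2$. Then $\theta_2|x_2|\le\theta_2\sqrt{w_2}\to0$. Along a further subsequence $z_0$ and $z_1$ converge, and the limits satisfy $x_0=x_1$, $w_0\ge w_1$, and $F(z_1)<0$. Thus $F^{t'}(z_0)\le F(z_0)\le F(z_1)$, and $K\le W(z_0)/V(z_1)\le1+c\epsilon$, which is false. So the weights stay away from $0$, and $K$ is attained at a triple with $\theta_1,\theta_2>0$.

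The same inequality shows that $z_1\ne z_2$, and hence $y_0>0$. Moreover $x_0>0$. Otherwise \eqref{eqt:U_monotone} and \eqref{eqt:U_convex} would give
\[
W(z_0)-\epsilon\le\frac{-1}{U(0,w_0)}\le\sum\theta_i\frac{-1}{U(0,w_i)}\le\sum\theta_iV(z_i),
\]
and again $K\le1+c\epsilon$.

Now regard $z_1,z_2$ as points of $\R^4$. Then $V$ is smooth near them, even if they lie on the axis. Since $F$ is harmonic where it is negative, and $\nabla F^{t'}(z_0)\ne0$,
\begin{equation}\label{eqt:VW}
V\Delta_4V=2|\nabla V|^2\ \text{ at }z_1,z_2,\qquad W\Delta_4W>2|\nabla W|^2\ \text{ at }z_0.
\end{equation}
Let $B=b_0+b_1x+b_2w$ agree with $W/K$ to first order at $z_0$. A direct computation shows that
\[
2|\nabla B|^2-B\Delta_4B=2b_1^2-8b_0b_2=:\beta
\]
is constant. Put $E_0=W/K-B$ and $E=V-B$. As $B$ is affine in $(x,w)$, all nearby triples satisfy
\begin{equation}\label{eqt:E}
E_0(\hat z_0)\le\sum\hat\theta_iE(\hat z_i),
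\end{equation}
with equality at the maximizing triple. Here $\hat z_0\in\HH$ is a smooth function of $\hat\theta_1$ and of $\hat z_1,\hat z_2\in\R^4$. Both $E_0$ and $\nabla E_0$ vanish at $z_0$. The first variations of \eqref{eqt:E} in $\hat\theta_1$ and $\hat z_i$ therefore give $E(z_i)=0$ and $\nabla E(z_i)=0$. So $B>0$ at the three points, and \eqref{eqt:VW} becomes
\begin{equation}\label{eqt:E_Laplace}
B\Delta_4E=\beta\ \text{ at }z_1,z_2,\qquad B\Delta_4E_0>\beta\ \text{ at }z_0.
\end{equation}

The geodesic through the three points generates a sphere or a hyperplane $S\subset\R^4$. Write $S=\{\ell=0\}$, where $\ell$ is affine in $(x,w)$ and $\nu=\nabla\ell$ has unit length on $S$. Move $\hat z_i$ with velocity $v_i$. Since $\ell(\hat z_0)=\sum\hat\theta_i\ell(\hat z_i)$, the velocity $v_0$ of $\hat z_0$ satisfies $\nu\cdot v_0=\sum\theta_i\,\nu\cdot v_i$. Its component along the geodesic can be chosen freely by varying the weights. The second variation of \eqref{eqt:E} is
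\[
\nabla^2E_0(z_0)[v_0,v_0]\le\sum\theta_i\nabla^2E(z_i)[v_i,v_i].
\]
Taking $v_1=v_2=0$ shows that $\nabla^2E_0(z_0)\le0$ in the direction of the geodesic. In the two rotational directions it equals $\partial_yE_0/y=0$. Taking one $v_i$ tangent to $S$ and the other two velocities zero shows that $\nabla^2E(z_i)\ge0$ on the tangent space of $S$. Hence
\[
\Delta_4E_0(z_0)\le\nabla^2E_0(z_0)[\nu,\nu],\qquad\nabla^2E(z_i)[\nu,\nu]\le\Delta_4E(z_i).
\]
Finally, take the velocity $B\nu$ at all three points. This is allowed because $B(z_0)=\sum\theta_iB(z_i)$. With \eqref{eqt:E_Laplace} we obtain
\[
\beta B(z_0)<B(z_0)^2\Delta_4E_0(z_0)\le\sum\theta_iB(z_i)^2\Delta_4E(z_i)=\beta B(z_0),
\]
a contradiction.
\end{proof}

\subsection{The interior estimate}
Next we exclude equality in \eqref{eqt:three_point} on the nonnegative levels of $F$, including the free boundary.

\begin{lemma}\label{lem:interior}
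Let $t>0$, and suppose that \eqref{eqt:three_point} holds for all triples. Then no triple satisfies $F^t(z_0)=F(z_1)=F(z_2)\ge0$.
\end{lemma}

\begin{proof}
Suppose that there is such a triple, with common value $\mu_0\ge0$. Since $F(z_0)>\mu_0$, the three points are distinct and $y_0>0$. By \eqref{eqt:U_monotone}, they do not lie on a vertical ray, and $x_0>0$. So they lie on a half-circle $S$, with center $(b,0)$ and radius $\rho$.

We claim that $F\ge\mu_0$ on $S$ near $z_1$ and $z_2$. Suppose instead that $F<\mu_0$ at a point of $S\cap\HH$ close to, say, $z_1$. Lower this point slightly, keeping $F<\mu_0$. The geodesic joining it to $z_2$ passes through a point vertically below $z_0$, where $F^t>\mu_0$. This contradicts \eqref{eqt:three_point}.

It follows that $y_1,y_2>0$. Indeed, if $y_i=0$, then $x=x_i+O(y^2)$ on $S$ near $z_i$. If $\mu_0>0$, odd reflection of the harmonic function $\psi+y^2/2$ shows that $F+y/2$ is smooth and even in $y$ near $z_i$. So $F=\mu_0-y/2+O(y^2)$ on $S$. If $\mu_0=0$, then $|x_i|=1$, while $(1-g(y))/y^2\to\infty$ by Lemma \ref{lem:corner}. So $F<0$ on $S\cap\HH$ near $z_i$. Both conclusions contradict the claim.

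Use the coordinates $z=(b,0)+\rho e^\tau(\cos\vartheta,\sin\vartheta)$, and put $F_0=F^t$, $F_1=F_2=F$. On $S$, the function $F_0$ has a local maximum at $z_0$ by \eqref{eqt:three_point}, and $F$ has local minima at $z_1,z_2$. Thus
\begin{equation}\label{eqt:theta_signs}
\partial_\vartheta F_j(z_j)=0\quad(j=0,1,2),\qquad\partial_\vartheta^2F_0(z_0)\le0\le\partial_\vartheta^2F_i(z_i)\quad(i=1,2).
\end{equation}
When $\mu_0=0$, second derivatives are those of a $C^2$ extension of $F|_\Omega$ across $\Gamma$. Since $\nabla F\ne0$ on $\Gamma$, this extension has locally the same sign as $F$, so \eqref{eqt:theta_signs} remains true. As $F_y<0$, we can write
\[
\nabla F_j(z_j)=-\frac1{T_j}(\cos\vartheta_j,\sin\vartheta_j),\qquad T_j>0.
\]
Lemma \ref{lem:Fy_bound}, applied at $z_0+te_1$, gives
\begin{equation}\label{eqt:r}
r:=\frac{T_0}{\sin\vartheta_0}>\frac43.
\end{equation}

For $\mu$ near $\mu_0$, let $\tau_j(\mu)$ be the small solution of $F_j(\tau,\vartheta_j)=\mu$. It is $C^1$, it is $C^2$ on $\{\mu\ge\mu_0\}$, and $\tau_j'(\mu_0)=-T_j/\rho$. The geodesics near $S$ are the curves
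\[
\tau=\alpha+\arsinh(\beta\cos\vartheta),\qquad\alpha,\beta\text{ small}.
\]
The one through the two points $(\tau_i(\mu),\vartheta_i)$, $i=1,2$, has $\alpha,\beta=O(|\mu-\mu_0|)$. Since $\cos\vartheta_0=\sum\theta_i\cos\vartheta_i$, it crosses the ray $\vartheta=\vartheta_0$ at $\tau=\sum\theta_i\tau_i(\mu)+O(|\mu-\mu_0|^3)$. At that point $F_0\le\mu$ by \eqref{eqt:three_point}. Therefore
\[
\tau_0(\mu)\le\sum\theta_i\tau_i(\mu)+O(|\mu-\mu_0|^3)
\]
on both sides of $\mu_0$. With second derivatives taken at $\mu_0$ from the right, we conclude that
\begin{equation}\label{eqt:tau}
T_0=\sum\theta_iT_i,\qquad\tau_0''\le\sum\theta_i\tau_i''.
\end{equation}

At $z_j$, equation \eqref{eqt:F_PDE} reads $(\partial_\tau^2+2\partial_\tau+\partial_\vartheta^2)F_j=-\rho/\sin\vartheta_j$. We also have $\partial_\tau F_j=-\rho/T_j$ and $\partial_\tau^2F_j=\rho^3\tau_j''/T_j^3$. Hence
\[
\rho^2\tau_j''=-\Psi_j-\frac{T_j^3}\rho\,\partial_\vartheta^2F_j(z_j),\qquad\Psi_j:=\frac{T_j^3}{\sin\vartheta_j}-2T_j^2.
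\]
By \eqref{eqt:theta_signs} and \eqref{eqt:tau}, $\sum\theta_i\Psi_i\le\Psi_0$. On the other hand, the AM--GM inequality $2T^3/s+r^3s^2\ge3rT^2$ gives
\[
\Psi_j\ge\Big(\frac{3r}2-2\Big)T_j^2+\frac{r^3}2\big(\cos^2\vartheta_j-1\big),
\]
with equality for $j=0$. By \eqref{eqt:r}, the right-hand side is a strictly convex function of $(T_j,\cos\vartheta_j)$. Since $\cos\vartheta_1\ne\cos\vartheta_2$, it follows that $\sum\theta_i\Psi_i>\Psi_0$, a contradiction.
\end{proof}

\subsection{Sliding}
The two estimates allow us to remove the shift.

\begin{proof}[Proof of Proposition \ref{prop:discs}]
Let $t_*$ be the least $t\ge0$ such that
\begin{equation}\label{eqt:sliding}
F^t(z_0)\le\max\{F(z_1),F(z_2),0\}\qquad\text{for all triples}.
\end{equation}
It exists because the condition is closed and holds for $t=1$. By Lemma \ref{lem:exterior}, \eqref{eqt:three_point} holds for all triples when $t=t_*$.

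Suppose that $t_*>0$, and let $0<t_n\uparrow t_*$. For each $n$ there is a triple with
\[
\mu_n:=\max\{F(z_1),F(z_2),0\}<F^{t_n}(z_0)<F(z_0).
\]
Moving $z_1$ and $z_2$ toward $z_0$ along the geodesic, we arrange that $F(z_1)=F(z_2)=\mu_n$. All three points now lie in the compact set $\{F\ge0\}$. A subsequence converges to a triple with $F^{t_*}(z_0)\ge F(z_1)=F(z_2)\ge0$. The first inequality is an equality by \eqref{eqt:sliding}, which contradicts Lemma \ref{lem:interior}.

Thus $t_*=0$. Since $F$ is even in $x$, the set $\Pi(\{F\le0\})$ is convex, and so is the function $x^2+f(x)^2$. Its derivative is $2a(x)$, and the tangent line inequality can be written as
\[
(x'-a(x))^2+f(x')^2\ge(x-a(x))^2+f(x)^2,\qquad x'\in\R.
\]
Every $z'\in\HH\setminus\Omega$ has $y'\ge f(x')$, so it lies outside the half-disc in the statement.
\end{proof}

\section{Uniqueness of the patch}\label{sec:uniqueness}
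We now compare two patches. Proposition \ref{prop:discs} enters through the sign of one kernel.

\subsection{The tangential kernel}
Let $\Omega$ be normalized. Fix $y\in(0,h)$, and let $z=(x,y)=(g(y),y)$ and $\sigma=\sigma(y)$. The vector $(-\sigma,1)$ is tangent to $\Gamma$ at $z$. Define
\[
k(z'):=(\partial_y-\sigma\partial_x)\frac{G(z,z')}y.
\]
This kernel is locally integrable, and $\int_\Omega k\dd z'=(F_y-\sigma F_x)(z)=0$.

\begin{lemma}\label{lem:kernel}
For $z'\in\HH$ the following hold.
\begin{enumerate}
\item If $z'\notin\Omega$ and $x'<x$, then $\displaystyle k(z')\ge\frac{\sigma(x-x')y'}{\pi\big((x-x')^2+y^2+y'^2\big)^2}>0$.
\item If $x'>x$ and $y'<y$, then $k(z')<0$.
\item If $y'<y$, then $\displaystyle|k(z')|\le\frac{2+\sigma}{2\pi y(y-y')}$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $\zeta$ as in \eqref{eqt:GH}, let
\[
\alpha:=-y\zeta_y=\frac{(x-x')^2+y'^2-y^2}{2yy'},\qquad\beta:=y\zeta_x=\frac{x-x'}{y'},\qquad R:=\sqrt{\zeta^2-1}.
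\]
Then $R^2=\alpha^2+\beta^2$ and $2\pi G=\arsinh(1/R)\le1/R$. Differentiating gives
\begin{equation}\label{eqt:k}
2\pi y^2k=\frac{\alpha+\sigma\beta}{R^2}-\arsinh\frac1R.
\end{equation}

For (1), note that $a(x)=x-y/\sigma$. By Proposition \ref{prop:discs},
\[
(x-x'-y/\sigma)^2+y'^2\ge y^2/\sigma^2+y^2,
\]
which says that $\sigma\alpha\ge\beta$. Since $\beta>0$, we get $R\le\alpha+\beta^2/(2\alpha)\le\alpha+\sigma\beta/2$. Hence
\[
2\pi y^2k\ge\frac{\alpha+\sigma\beta-R}{R^2}\ge\frac{\sigma\beta}{2\zeta^2},
\]
which is the stated bound.

For (2), apply $\partial_y-\sigma\partial_x$ to the denominator in \eqref{eqt:G_lift}. The result is $2(y-sy')+2\sigma(x'-x)>0$.

For (3), \eqref{eqt:k} gives $2\pi y^2|k|\le(2+\sigma)/R$, and $R\ge(y^2-y'^2)/(2yy')\ge(y-y')/y$.
\end{proof}

\subsection{Comparison with a dilated patch}
Let $\Omega_1,\Omega_2$ be normalized Sadovskii patches, possibly equal, with data $g_i,h_i,\sigma_i$. Let $\lambda>1$ satisfy $\lambda h_2\ge h_1$. Fix $y\in(0,h_1)$, and let $k$ be the tangential kernel of $\Omega_1$ at $z=(x,y)=(g_1(y),y)$. We dilate $\Omega_2$ and translate it so that its right boundary passes through $z$. That is, we set
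\[
b:=x-\lambda g_2(y/\lambda),\qquad\tilde g(s):=b+\lambda g_2(s/\lambda),
\]
\[
\tilde\Omega:=\lambda\Omega_2+be_1=\{0<y'<\lambda h_2,\ 2b-\tilde g(y')<x'<\tilde g(y')\}.
\]
Then
\begin{equation}\label{eqt:gap}
(\tilde g-g_1)(y)=0,\qquad(\tilde g-g_1)'(s)=\sigma_1(s)-\sigma_2(s/\lambda).
\end{equation}
The set $\tilde\Omega$ is a Sadovskii patch, and its function $\tilde F$ satisfies $\tilde F_y=\sigma_2(y/\lambda)\tilde F_x$ and $\tilde F_x<0$ at $z$. Subtracting the integrals of $k$ over the two patches, we obtain
\begin{equation}\label{eqt:comparison}
\big(\sigma_1(y)-\sigma_2(y/\lambda)\big)\,|\tilde F_x(z)|=\int_{\tilde\Omega\setminus\Omega_1}k\dd z'-\int_{\Omega_1\setminus\tilde\Omega}k\dd z'.
\end{equation}
Note that the two traveling speeds do not appear. For $d>0$, let
\[
L_d:=\{0<y'<h_1,\ -g_1(y')-d<x'<-g_1(y')\}
\]
be the layer of width $d$ to the left of $\Omega_1$.

\begin{lemma}\label{lem:strong}
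Suppose that $\lambda>1$, $\lambda h_2\ge h_1$, and $\sigma_2(s/\lambda)\le\sigma_1(s)$ for all $s\in(0,h_1)$. Then $\lambda h_2>h_1$, and for every $y\in(0,h_1)$,
\begin{equation}\label{eqt:strong}
\big(\sigma_1(y)-\sigma_2(y/\lambda)\big)\,|\tilde F_x(z)|\ge\int_{L_{2(\lambda-1)}}k\dd z'>0.
\end{equation}
\end{lemma}

\begin{proof}
If $\lambda h_2=h_1$, integrating the hypothesis over $(0,h_1)$ gives $\lambda\le1$. So $\lambda h_2>h_1$.

By \eqref{eqt:gap}, $\tilde g-g_1$ is non-decreasing on $[0,h_1]$ and vanishes at $y$. Its value at $0$ is $e:=b+\lambda-1\le0$. On $(0,h_1)$ we therefore have $\tilde g\ge\min\{x,g_1\}>0$ and
\[
2b-\tilde g\le2b-e-g_1=e-2(\lambda-1)-g_1\le-g_1-2(\lambda-1).
\]
Since $\tilde g$ is strictly decreasing and $\tilde g(y)=x$, it follows that
\[
\Omega_1\setminus\tilde\Omega\subset\{x'>x,\ y'<y\},\qquad L_{2(\lambda-1)}\subset\tilde\Omega\setminus\Omega_1\subset\{x'<x\}.
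\]
Now apply parts (1) and (2) of Lemma \ref{lem:kernel} in \eqref{eqt:comparison}.
\end{proof}

We must also prevent the height where the slopes agree from escaping to the axis. In the next lemma no ordering is assumed below that height.

\begin{lemma}\label{lem:no_escape}
For every $\lambda_0>1$ there is $y_*\in(0,h_1)$ with the following property. Suppose that $\lambda\ge\lambda_0$, $\lambda h_2\ge h_1$, $y\in(0,h_1)$, and $\sigma_2(s/\lambda)\le\sigma_1(s)$ for $s\in[y,h_1)$, with equality at $s=y$. Then $y\ge y_*$.
\end{lemma}

\begin{proof}
Suppose that there is a sequence of such pairs $(\lambda,y)$ with $y\to0$. Write $\sigma=\sigma_1(y)=\sigma_2(y/\lambda)$ and $d=(\lambda_0-1)/2$. For small $y$ we have $b\le1-\lambda_0g_2(y)\le-d$ and $x\ge1-d$. Also $\tilde g\ge g_1$ on $[y,h_1]$ by \eqref{eqt:gap}, and $\tilde g>x\ge g_1-d$ on $[0,y)$. Hence, on $(0,h_1)$,
\[
\tilde g>0,\qquad2b-\tilde g\le-g_1-d.
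\]
Let $N$ be the set of points with $y'<y$ and with $x'$ between $g_1(y')$ and $\tilde g(y')$. Then
\[
\Omega_1\setminus\tilde\Omega\subset N,\qquad L_d\subset\tilde\Omega\setminus(\Omega_1\cup N)\subset\{x'<x\}.
\]
The left-hand side of \eqref{eqt:comparison} is zero. By Lemma \ref{lem:kernel}(1),
\begin{equation}\label{eqt:far}
\int_N|k|\dd z'\ge\int_{L_d}k\dd z'\ge c_0\sigma,
\end{equation}
where $c_0>0$ depends only on $\Omega_1$ and $d$.

By \eqref{eqt:gap}, the width of $N$ at height $y'=\theta y$ is at most $(y-y')\,\sigma\,\epsilon(\theta)$, where
\[
\epsilon(\theta):=\sup_{\theta\le s\le1}\left|\frac{\sigma_1(sy)}{\sigma_1(y)}-\frac{\sigma_2(sy/\lambda)}{\sigma_2(y/\lambda)}\right|.
\]
Both $y$ and $y/\lambda$ tend to $0$. By Lemma \ref{lem:corner}, the two quotients are uniformly bounded for $s\in(0,1]$, and they tend to $1$ uniformly on $[\theta,1]$ for each $\theta>0$. Lemma \ref{lem:kernel}(3) and dominated convergence give
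\[
\int_N|k|\dd z'\le\frac{2+\sigma}{2\pi}\,\sigma\int_0^1\epsilon(\theta)\dd\theta=o(\sigma).
\]
This contradicts \eqref{eqt:far}.
\end{proof}

\begin{proposition}\label{prop:slopes}
If $y_1\in(0,h_1]$, $y_2\in(0,h_2]$, and $\sigma_1(y_1)\le\sigma_2(y_2)$, then $y_1\le y_2$.
\end{proposition}

\begin{proof}
For $\delta\in(0,h_1)$, let
\[
\lambda_\delta:=\max\big\{y_1/y_2:\ y_1\in[\delta,h_1],\ y_2\in(0,h_2],\ \sigma_1(y_1)\le\sigma_2(y_2)\big\}.
\]
The set of admissible pairs contains $(h_1,h_2)$. It is compact, because $\sigma_1$ has a positive lower bound on $[\delta,h_1]$ and $\sigma_2(0^+)=0$. So the maximum exists, and $\lambda_\delta h_2\ge h_1$. If $s\in[\delta,h_1]$ and $0<s'<s/\lambda_\delta$, then $\sigma_2(s')<\sigma_1(s)$. By continuity,
\begin{equation}\label{eqt:ordered}
\sigma_2(s/\lambda_\delta)\le\sigma_1(s),\qquad s\in[\delta,h_1].
\end{equation}
Equality holds at the first component $y_\delta$ of a maximizing pair.

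If the proposition fails, there is $\lambda_0>1$ such that $\lambda_\delta\ge\lambda_0$ for all small $\delta$. Lemma \ref{lem:no_escape} gives $y_\delta\ge y_*$, so $\lambda_\delta=\lambda_{y_*}=:\lambda$ for all small $\delta$. Thus \eqref{eqt:ordered} holds on all of $(0,h_1]$ with this $\lambda>1$, and equality holds at some height. If that height is less than $h_1$, we contradict \eqref{eqt:strong}. If it is $h_1$, then $\sigma_2(h_1/\lambda)=\infty$, so $\lambda h_2=h_1$. This also contradicts Lemma \ref{lem:strong}.
\end{proof}

\subsection{Proof of the main result}
Proposition \ref{prop:slopes} gives convexity when applied to one patch, and uniqueness when applied to two.

\begin{proof}[Proof of Theorem \ref{thm:main_formal}]
By Section \ref{sec:apriori}, every Sadovskii patch can be normalized by a translation and a dilation. Let $\Omega_1,\Omega_2$ be normalized. Comparing each patch with itself in Proposition \ref{prop:slopes} shows that $\sigma_i$ is strictly increasing. Hence it is a bijection from $(0,h_i]$ onto $(0,\infty]$. Comparing the two patches in both orders gives $\sigma_1^{-1}=\sigma_2^{-1}$. So $h_1=h_2$ and $\sigma_1=\sigma_2$. Since $g_1(0)=g_2(0)=1$, we conclude that $\Omega_1=\Omega_2$. As $\Omega_*$ is normalized, this proves uniqueness.

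The upper bound in \eqref{eqt:pinching} is the inequality $(x^2+f^2)''\ge0$ of Proposition \ref{prop:discs}. For the lower bound, Lemma \ref{lem:strong} now applies to $\Omega_1=\Omega_2=\Omega_*$ with every $\lambda>1$. Divide \eqref{eqt:strong} by $\lambda-1$ and let $\lambda\to1$. Since $\tilde F_x(z)=F_x(g(y/\lambda),y/\lambda)$, we get
\[
y\,\sigma'(y)\,|F_x(z)|\ge2\int_0^hk\big(-g(y'),y'\big)\dd y'>0.
\]
As $f'=-1/\sigma(f)$ on $(0,1)$, this shows that $f''(x)<0$ for $0<|x|<1$. At the top, Fatou's lemma in \eqref{eqt:Fx} gives $\liminf_{x\to0^+}\big(-F_x(P(x))/x\big)>0$. Since $f'=-F_x/F_y$, we also have $f''(0)<0$. In particular, the support $\{|x|\le1,\ |y|\le f(x)\}$ of the dipole is strictly convex.

Finally, Lemma \ref{lem:corner} gives $1-g(y)=(1+o(1))\,\pi y/(4\ln(1/y))$. Therefore $\ln\frac1{1-x}=(1+o(1))\ln\frac1{f(x)}$ as $x\to1^-$, and \eqref{eqt:f_corner} follows from $f'=-1/\sigma(f)$.
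\end{proof}

\appendix

\section{Useful formulas}\label{apx:formulas}
Direct integration gives
\begin{equation}\label{eqt:G_lift}
\frac{G(z,z')}y=\frac{y'}{2\pi}\int_{-1}^1\frac{\dd s}{(x-x')^2+y^2+y'^2-2syy'}.
\end{equation}
This yields \eqref{eqt:Newton} on using spherical coordinates for $\eta'$. Next, write
\begin{equation}\label{eqt:GH}
\zeta:=\frac{(x-x')^2+y^2+y'^2}{2yy'},\qquad G=\frac{Q_0(\zeta)}{2\pi},\qquad H:=\frac{Q_1(\zeta)}{2\pi},
\end{equation}
with the Legendre functions
\[
Q_0(\zeta)=\frac12\ln\frac{\zeta+1}{\zeta-1},\qquad Q_1(\zeta)=\zeta Q_0(\zeta)-1=\int_0^1\frac{s^2\dd s}{\zeta^2-s^2}=\frac12\int_{-1}^1\frac{s\dd s}{\zeta-s}.
\]
Both are positive and decreasing for $\zeta>1$, and
\[
Q_1'=Q_0+\zeta Q_0',\qquad Q_1-\zeta Q_1'=-Q_0'=\frac1{\zeta^2-1}.
\]
Since $\zeta_y=1/y'-\zeta/y$ and $\zeta_{y'}=1/y-\zeta/y'$, we find
\begin{equation}\label{eqt:id1}
-y\,\partial_y\frac Gy=\frac1{2\pi}\Big(\frac{Q_1'}y-\frac{Q_0'}{y'}\Big)=\partial_{y'}H+\frac H{y'}.
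\end{equation}
Together with $\zeta_x=-\zeta_{x'}=(x-x')/(yy')$, this gives
\begin{equation}\label{eqt:id2}
y\,(y\partial_x-x\partial_y)\frac Gy=(x'\partial_{y'}-y'\partial_{x'})H+\frac{x'}{y'}H.
\end{equation}
The last expression for $Q_1$ shows that $\int_\R H\dd x'=\frac{yy'}2\int_{-1}^1s\,(y^2+y'^2-2syy')^{-1/2}\dd s$. As $H$ is even in $x-x'$,
\begin{equation}\label{eqt:H_line}
\int_x^\infty H\dd x'=\int_{-\infty}^xH\dd x'=\frac{\min\{y,y'\}^2}{6\max\{y,y'\}},\qquad\int_0^\infty\!\int_{-\infty}^x\frac H{y'}\dd x'\dd y'=\frac y4.
\end{equation}
Finally, as a function of $y'$, $\zeta$ decreases until $y'^2=(x-x')^2+y^2$, where it attains its minimum. Hence
\begin{equation}\label{eqt:H_sup}
\sup_{y'>0}H=\frac1{2\pi}Q_1\Big(\sqrt{1+(x-x')^2/y^2}\Big),\qquad\int_{-\infty}^x\sup_{y'>0}H\dd x'=\frac y4\int_0^1\frac{s^2\dd s}{\sqrt{1-s^2}}=\frac{\pi y}{16}.
\end{equation}

\end{document}
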